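\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\W{\mathcal{W}}
\def\Sch{\mathcal{S}}
\def\Ad{\mathrm{Ad}}
\def\ev{\mathrm{ev}}
\def\tr{\mathrm{tr}\,}
\def\diag{\mathrm{diag}}
\def\fin{\mathrm{fin}}
\def\bm{\mathbf{m}}
\def\bn{\mathbf{n}}
\def\ba{\mathbf{a}}
\def\br{\mathbf{r}}
\newcommand{\lie}[1]{\mathfrak{#1}}

\title{Ikeda lifts to the quaternionic groups of type $F_4$, $E_6$, $E_7$ and $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Holomorphic cusp forms of one variable are lifted to non-holomorphic cusp forms on the quaternionic exceptional groups of real rank four, and the Fourier expansions of the lifts are given. In particular, every Hecke eigenform in $S_{2k}(SL_2(\Z))$ with $k$ odd lifts to a cuspidal eigenform of level one and weight $k+13$ on $E_8$. The role of holomorphy in Ikeda's construction is taken over by the gradient type equation for discrete series Whittaker functions.
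\end{abstract}

\maketitle

\section{Introduction}

Let $f\in S_{2k}(SL_2(\Z))$ be a Hecke eigenform, and let $G$ be a simple group over $\Q$ with a maximal parabolic subgroup $P$. At each prime $p$, the Satake parameter of $f$ defines a representation of $G(\Q_p)$ induced from a character of $P$. A cusp form on $G$ with these local components is called an Ikeda lift of $f$. Arthur's conjectures \cite{A} predict such non-tempered forms, subject to a sign condition, when the derived group of the dual Levi subgroup commutes with an $SL_2$.

For groups acting on tube domains, the lifts are holomorphic and can be written as Fourier series. The Saito--Kurokawa lift \cite{EZ} was extended to symplectic and unitary groups by T. Ikeda \cite{I1,I2}, to quaternion unitary groups by S. Yamana \cite{Y}, and to the Hermitian form of $E_7$ by H. Kim and T. Yamauchi \cite{KY}. Ikeda and Yamana \cite{IY} recast the method in terms of local Whittaker functionals.

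Non-holomorphic lifts have mostly been obtained from theta correspondences. Examples are the lifts to $G_2$ of W. T. Gan and N. Gurevich \cite{GG} and the lifts to $SO(4,4)$ of A. Pollack \cite{P2}. Such a construction needs a larger group in which $G$ is a member of a dual pair, and there is none for $E_8$. In this paper we construct the lifts attached to the Heisenberg parabolic subgroup for the quaternionic forms of $F_4$, $E_6$, $E_7$ and $E_8$. We know of no earlier Ikeda lift to $E_8$.

The archimedean input has a counterpart in K. Taniguchi's paper \cite{T} on $Spin(2n,2)$, which builds on H. Yamashita's work. There, discrete series Whittaker functions are treated as solutions of a gradient type equation. The solutions of moderate growth are counted, they exist for only one sign of the character, and the symmetries of the equation act on them. For quaternionic groups the corresponding count is due to N. Wallach \cite{W} and Pollack \cite{P1}. We apply it to symmetries which are not given by group elements, namely the spectral projections of a Jacobi group. This shows that the Whittaker function generates an irreducible representation of that group. The sign condition then removes every degenerate term from the Fourier series.

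The closest earlier work is Pollack's characterization of quaternionic cusp forms by their Fourier and Fourier--Jacobi expansions \cite{P3}. He shows there that certain Fourier--Jacobi coefficients are holomorphic modular forms, and he proves a converse theorem. The idea of \S\ref{ss:auto} comes from that theorem, although we give a complete proof. Fourier--Jacobi expansions of these forms are also studied by H. Narita \cite{N}. Our $p$-adic arguments follow the pattern of \cite{IY}.

We now describe the contents. In \S\ref{s:group}, we introduce the group $G$ attached to a Jordan algebra $J$ of dimension $n=6,9,15$ or $27$, and its Heisenberg parabolic subgroup $P=MN$. The characters of $N$ are indexed by quadruples $w=(a,T,c,d)$ with $T,c\in J$, and they have a quartic invariant $q(w)$. In \S\ref{s:real}, we recall the Whittaker function $\W_w$ of weight $\ell$, which is defined for $w$ in an open orbit $\Omega$, and prove the following.

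\begin{theorem}[Theorem~\ref{thm:real}]
Suppose $w=(0,T,0,d)\in\Omega$ and $\kappa=\ell+1-n/2>1$. Restricted to the Jacobi group, the right translates of $\W_w$ generate an irreducible unitary representation. It is the tensor product of a Weil representation and the holomorphic discrete series of weight $\kappa$.
\end{theorem}

The $p$-adic counterpart is proved in \S\ref{s:padic}. In \S\ref{s:lift}, the local results are assembled into a Fourier series. Let $Mp$ be the metaplectic cover of $SL_2$.

\begin{theorem}[Theorem~\ref{thm:main}]
Suppose $\kappa\ge2$ and $\ell=\kappa+n/2-1\in\Z$. Let $\sigma$ be an irreducible cuspidal representation of $Mp(\A)$ which is holomorphic of weight $\kappa$ and has no supercuspidal component. Then there is a non-zero $G(\A_\fin)$-map from the degenerate principal series attached to $\sigma$ to the space of quaternionic cusp forms of weight $\ell$ on $G$.
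\end{theorem}

This map is given by the series \eqref{eq:F}. For $E_8$ and level one, the result takes a classical shape.

\begin{theorem}[Theorem~\ref{thm:E8}]
Let $G$ be of type $E_8$ and let $k$ be odd. Let $f\in S_{2k}(SL_2(\Z))$ be an eigenform, and let $h=\sum c_h(t)e^{2\pi it\tau}$ be the corresponding form of weight $k+1/2$ in Kohnen's plus space. Then $f$ has an Ikeda lift which is a cuspidal Hecke eigenform of level one and weight $k+13$ on $G$. Its Fourier coefficient at an integral point $w=(0,1,c,d)$ of $\Omega$ is $c_h(-q(w))$.
\end{theorem}

The first example has weight $22$ and comes from the cusp form of weight $18$. We do not treat supercuspidal components or base fields other than $\Q$.

We close the introduction with some notation. Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$. Right translation is denoted by $R$. The letter $C$ stands for positive constants which may change from line to line. In $SL_2$ we put
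\[
\bn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
\bm(r)=\diag(r,r^{-1}),\qquad \ba(y)=\bm(\sqrt y),
\]
and $\bar\bn(b)$ is the transpose of $\bn(b)$. The same symbols denote lifts to $Mp$, which are the canonical ones for $\bn$, $\bar\bn$ and $\ba$.

\section{The group $G$ and its parabolic subgroups}\label{s:group}

\subsection{Structure of $G$}\label{ss:structure}

Let $D$ be a positive definite composition algebra over $\Q$, of dimension $e=1,2,4$ or $8$. Let $J$ be the Jordan algebra of Hermitian $3\times3$ matrices over $D$, and put
\[
n=\dim J=3e+3,\qquad \rho=n/2+1.
\]
We write $\det x$, $x^\#$ and $(x,y)$ for the norm, the adjoint and the trace form, and $x\times y=(x+y)^\#-x^\#-y^\#$. A maximal order of $D$ defines a lattice $J(\Z)$.

Let $G$ be the adjoint group with Lie algebra
\[
\lie g=\lie{sl}_3\oplus\lie m_0\oplus(\Q^3\otimes J)\oplus((\Q^3)^*\otimes J),
\]
where $\lie m_0$ is the Lie algebra preserving $\det$ (cf. \cite{P1}). Its type is $F_4$, $E_6$, $E_7$ or $E_8$, respectively. Let $E_{ij}$ be the matrix units, and let $v_i$, $\delta_i$ be the standard dual bases, with $v_1\wedge v_2=\delta_3$, $\delta_1\wedge\delta_2=v_3$ and cyclically. Besides the natural action of $\lie{sl}_3\oplus\lie m_0$, we need the brackets
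\begin{gather*}
[v_i\otimes x,v_j\otimes y]=(v_i\wedge v_j)\otimes(x\times y),\qquad
[\delta_i\otimes x,\delta_j\otimes y]=(\delta_i\wedge\delta_j)\otimes(x\times y),\\
[\delta_i\otimes x,v_j\otimes y]=(x,y)E_{ji}\qquad(i\ne j).
\end{gather*}

The cocharacters $\diag(r,1,r^{-1})$ and $\diag(r,r,r^{-2})$ define maximal parabolic $\Q$-subgroups $P=MN$ and $Q=LU$, with
\begin{align*}
\lie n&=\lie g_1\oplus\Q E_{13},&
\lie g_1&=\Q E_{12}\oplus(v_1\otimes J)\oplus(\delta_3\otimes J)\oplus\Q E_{23},\\
\lie u&=(v_1\otimes J)\oplus(v_2\otimes J)\oplus\lie u_2,&
\lie u_2&=(\delta_3\otimes J)\oplus\Q E_{13}\oplus\Q E_{23}.
\end{align*}
The group $P$ is the stabilizer of the line $\Q E_{13}$, on which it acts by a character $\nu$. Its modular character is $|\nu|^{2\rho}$. The group $Q$ stabilizes the plane $\Q E_{13}\oplus\Q E_{23}$. Put
\[
N_0=\exp(\Q E_{13}),\quad U_2=\exp\lie u_2,\quad
X=\exp(v_2\otimes J),\quad Y=\exp(v_1\otimes J),
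\]
regarded as algebraic groups. We identify $X\subset M$ with $J$.

The relative root system is of type $F_4$. We order it so that $P$ and $Q$ are standard and the long simple roots $\alpha_1$, $\alpha_2$ have root vectors $E_{12}$, $v_2\otimes e_{11}$, where $e_{11}=\diag(1,0,0)\in J$. Let $H_1\subset L$ and $H_2\subset M$ be the corresponding groups $SL_2$. They generate a split group $H$ of type $A_2$. The vectors
\begin{equation}\label{eq:top}
E_{13},\qquad E_{23},\qquad \delta_3\otimes e_{11}
\end{equation}
belong to the roots $2342$, $1342$ and $1242$. Hence they lie in the nilradical of every proper standard parabolic subalgebra. The last two span the standard representation of $H_2$.

\subsection{Characters of $N$}

Let $W$ be the dual space of $\lie g_1$, with the contragredient action of $M$. Each $w\in W$ defines a character $\psi_w$ of $N$, trivial on $N_0$. For $Z\in J$, put
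\[
\br(Z)=\Ad(\exp(v_2\otimes Z))E_{12}
=E_{12}-v_1\otimes Z+\delta_3\otimes Z^\#-\det(Z)E_{23}.
\]
We write $w=(a,T,c,d)$ when
\[
p_w(Z):=w(\br(Z))=a\det Z+(T,Z^\#)+(c,Z)+d.
\]
Thus $X$ acts by translating the variable $Z$. Freudenthal's quartic form
\[
q(w)=(ad-(T,c))^2+4a\det c+4d\det T-4(T^\#,c^\#)
\]
satisfies $q(mw)=\nu(m)^{-2}q(w)$. Over $\C$, the set $q\ne0$ is a single $M$-orbit. Moreover, the simply connected cover of the derived group of $M$ is transitive on each non-zero level set of $q$, with connected stabilizers \cite{SK}.

Let $\Omega$ be the set of $w\in W(\R)$ such that $q(w)\ne0$ and $p_w$ has no zero on the tube domain $\mathrm{Im}\,Z>0$. The $M(\R)$-orbit of the line $\C\br(i)$ consists of the lines $\C\br(Z)$ with $\pm\mathrm{Im}\,Z>0$. Therefore $\Omega$ is a union of open $M(\R)$-orbits.

\begin{lemma}\label{lem:Omega}
\begin{enumerate}
\item $w=(0,T,c,d)$ lies in $\Omega$ if and only if $T$ is positive or negative definite and $q(w)<0$.
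\item $\Omega$ is a single $M(\R)$-orbit.
\item $C^{-1}\|w\|\le|p_w(i)|\le C\|w\|$ on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $w=(0,T,c,d)\in\Omega$. By Hurwitz's theorem, $(T,Z^\#)=\lim_{r\to\infty}r^{-2}p_w(rZ)$ either is identically zero or has no zero on the tube. We may assume $T=\diag(t_1,t_2,t_3)$. On diagonal matrices this function is $z_1z_2z_3\sum t_j/z_j$, which has a zero if two of the $t_j$ have opposite signs. So $T$ is semidefinite, and it is definite because $\Omega$ is open.

If $T$ is definite, then $(M\cap L)(\R)$ and $X(\R)$ move $w$ to a point $(0,1,0,d)$, where $q=4d$. The quadratic form $\tr Z^\#$ has signature $(1,n-1)$ and is positive on the positive cone. Hence its real values on the tube are exactly the negative numbers. This proves (1).

The group $H_2(\R)$ moves any $w$ to a point with $a=0$, and the torus of $H_1$ rescales $d$. This gives (2). If the lower bound in (3) failed, a limit of zero-free polynomials of norm one would vanish at $i$, contrary to Hurwitz's theorem.
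\end{proof}

\subsection{The Jacobi group}\label{ss:jacobi}

Put $G^J=U\rtimes H_1$. It contains $N$. Fix $T$ with $\det T\ne0$, and put
\[
w_t=(0,T,0,-t/(4\det T)),\qquad\text{so that}\quad q(w_t)=-t.
\]
The map $x\mapsto T\times x$ is bijective. Hence each $w=(0,T,c,d)$ is uniquely of the form $x^{-1}w_t$ with $x\in X$; here $c=T\times x$. We identify $SL_2$ with $H_1$, in a way depending on $T$, by
\[
\bn(b)=\exp(-4b\det(T)E_{12}),\qquad \bm(r)=\diag(r,r^{-1},1).
\]
Then $\psi_{w_t}(\bn(b))=\psi(tb)$ and $\nu(\bm(r))=r$.

Let $\psi_T$ be the restriction of $\psi_{w_t}$ to $U_2$. The quotient of $U$ by the kernel of the corresponding linear form is a Heisenberg group, polarized by $X$ and $Y$. Let $\omega$ be its Weil representation, a representation of $U\rtimes Mp$ on the Schwartz space $\Sch(X)$ (cf. \cite{Ku}). The group $X$ acts by translations, and $\ev(\varphi)=\varphi(0)$ is $(N,\psi_{w_0})$-equivariant. With $R_T(c)=q(0,T,c,0)$, we have
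\begin{equation}\label{eq:weil}
\begin{split}
\omega(\bn(b))\varphi(x)&=\psi(bR_T(T\times x))\varphi(x),\\
\omega(\bm(r))\varphi(x)&=\chi(\bm(r))|r|^{n/2}\varphi(rx).
\end{split}
\end{equation}
Adelically, $\theta(\varphi)=\sum_{x\in X(\Q)}\varphi(x)$ is invariant under $G^J(\Q)$.

The character $\chi$ is a ratio of Weil indices, and depends only on the dimension and the determinant of $R_T$ modulo squares. This determinant is an invariant polynomial of degree $2n$ in $T$, hence a constant multiple of the square $(\det T)^{2e+2}$. So \emph{$\chi$ does not depend on $T$}. In terms of the diagonal entries $c_j$ and the off-diagonal entries $x_j\in D$ of $c$,
\begin{equation}\label{eq:R1}
R_1(c)=(c_1+c_2-c_3)^2-4c_1c_2+4\sum_{j=1}^3x_j\bar x_j .
\end{equation}

\section{Quaternionic Whittaker functions}\label{s:real}

\subsection{Pollack's results}

Let $K$ be the maximal compact subgroup of $G(\R)$ used in \cite{P1}; it contains $SO(3)\subset SL_3(\R)$. It has a normal subgroup $SU(2)$, through which it acts on $V_\ell=\mathrm{Sym}^{2\ell}\C^2$. Consider smooth functions $F:G(\R)\to V_\ell$ with $F(gk)=k^{-1}F(g)$. The gradient type operator $\mathcal D_\ell$ is the covariant derivative, followed by the projection to the part on which $SU(2)$ acts by $\mathrm{Sym}^{2\ell-1}$. For $\ell\ge n+1$, $V_\ell$ is the minimal $K$-type of a quaternionic discrete series \cite{GW}, and $\mathcal D_\ell$ is its Schmid operator. We denote by $S_\ell(G)$ the space of $V_\ell$-valued cuspidal automorphic forms on $G(\Q)\backslash G(\A)$ which are $K$-equivariant and killed by $\mathcal D_\ell$.

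\begin{theorem}[{\cite[Theorem 1.2.1]{P1}}]\label{thm:pollack}
Let $\ell\ge1$ and $w\in\Omega$. The solutions of $\mathcal D_\ell F=0$ which have moderate growth and satisfy $F(ugk)=\psi_w(u)k^{-1}F(g)$ for $u\in N(\R)$, $k\in K$, form a space of dimension one. For a fixed basis $\{\mathbf v_l\}$ of $V_\ell$, it is spanned by the function $\W_w$ with
\[
\W_w(m)=\nu(m)^\ell|\nu(m)|\sum_{l=-\ell}^{\ell}
\Bigl(\frac{|\zeta|}{\zeta}\Bigr)^{l}K_l(|\zeta|)\,\mathbf v_l,
\qquad \zeta=2\pi p_{m^{-1}w}(i),
\]
for $m\in M(\R)$. Here $K_l$ is the modified Bessel function.
\end{theorem}

In particular,
\begin{equation}\label{eq:homog}
\W_{mw}(mg)=\nu(m)^\ell|\nu(m)|\,\W_w(g).
\end{equation}
By uniqueness, $\W_w$ is an eigenfunction of the center of $U(\lie g)$. By Lemma~\ref{lem:Omega} (2), the eigenvalues do not depend on $w$.

\begin{lemma}\label{lem:bound}
For $\mathcal U\in U(\lie g)$ and $A\ge\ell$, there is a constant $C$ such that
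\[
\|R(\mathcal U)\W_w(mkg)\|\le C\|g\|^C|\nu(m)|^{\ell+1}\|m^{-1}w\|^{-A}
\]
for all $w\in\Omega$, $m\in M(\R)$, $k\in K$ and $g\in G(\R)$.
\end{lemma}

\begin{proof}
Write $kg=um_1k_1$ with $u\in N(\R)$. The norms of $m_1^{\pm1}$ are at most $C\|g\|^C$. By \eqref{eq:homog}, it is therefore enough to treat the point $mkg=1$. Decompose $\mathcal U$ in $U(\lie n)U(\lie m)U(\lie k)$. The first factor contributes a polynomial in $w$. The derivatives of $\zeta$ along $\lie m$ are $O(\|w\|)$, and $|\zeta|$ is comparable to $\|w\|$ by Lemma~\ref{lem:Omega} (3). The derivatives of order $r$ of $(|\zeta|/\zeta)^lK_l(|\zeta|)$ are $O(|\zeta|^{-\ell-r}e^{-|\zeta|/2})$. The bound follows.
\end{proof}

\subsection{Restriction to the Jacobi group}

For $\kappa\in\frac12\Z$ with $\kappa>1$, let $D_\kappa$ be the space of smooth vectors in the discrete series of $Mp(\R)$ with lowest weight vector $\xi_\kappa$ of weight $\kappa$. Up to scalars, it has one continuous Whittaker functional for $\bn(b)\mapsto\psi(tb)$ if $t>0$, and none if $t<0$. We normalize this functional by
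\[
\Lambda_{t,\infty}(\ba(y)\xi_\kappa)=y^{\kappa/2}e^{-2\pi ty},
\qquad\text{so that}\quad
\Lambda_{t,\infty}=t^{-\kappa/2}\Lambda_{1,\infty}\circ\ba(t).
\]
We use two classical facts, which come from Whittaker's differential equation. First, the irreducible subrepresentations of $L^2(\bn(\R)\backslash Mp(\R),\psi)$ are the closures of the Whittaker models of the $D_\kappa$. Secondly,
\begin{equation}\label{eq:leading}
\xi\longmapsto\lim_{y\to0}y^{-\kappa/2}\Lambda_{1,\infty}(\ba(y)\xi)
\end{equation}
is a non-zero continuous functional on $D_\kappa$.

\begin{theorem}\label{thm:real}
Suppose $T$ is definite and $\kappa=\ell+1-n/2>1$. There is a map
$B_\infty:G(\R)\to(\Sch(X(\R))\hat\otimes D_\kappa)\otimes V_\ell$ such that
\[
\W_{w_t}(jg)=(\ev\otimes\Lambda_{t,\infty})(j\cdot B_\infty(g))
\]
for all $t>0$, $j\in G^J(\R)$ and $g\in G(\R)$.
\end{theorem}

\begin{proof}
Put $w=w_1=(0,T,0,d)$ and $\mathcal L=L^2(N(\R)\backslash G^J(\R),\psi_w)$. We use the coordinates $x\ba(y)k$, with $x\in X(\R)$ and $k\in K\cap H_1(\R)$. The invariant measure is $y^{-2}dx\,dy\,dk$.

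\noindent\textbf{Step 1.}
For $m=x\ba(y)$, we have $\nu(m)=y^{1/2}$ and
\[
p_{m^{-1}w}(Z)=(T,(Z+y^{1/2}x)^\#)+yd.
\]
Hence $\|m^{-1}w\|\ge C^{-1}(1+\|y^{1/2}x\|+y^{1/2})$. Lemma~\ref{lem:bound} gives, for every $A$,
\begin{equation}\label{eq:upper}
\int_{X(\R)}\|R(\mathcal U)\W_w(x\ba(y)kg)\|^2dx\le C\|g\|^Cy^\kappa(1+y)^{-A}.
\end{equation}
Integrating the component $l=0$ over $\|y^{1/2}x\|\le1$, we also get
\begin{equation}\label{eq:lower}
\int_{X(\R)}\|\W_w(x\ba(y))\|^2dx\ge C^{-1}y^\kappa\qquad(y\le1).
\end{equation}
Put $\Psi_g(j)=\W_w(jg)$. Since $\kappa>1$, \eqref{eq:upper} shows that $g\mapsto\Psi_g$ is a smooth map of moderate growth from $G(\R)$ to $\mathcal L^\infty\otimes V_\ell$.

\noindent\textbf{Step 2.}
Let $\mathcal V\subset\mathcal L$ be the closed span of the components of all the $\Psi_g$. It is invariant under $G^J(\R)$. Let $E$ be the orthogonal projection onto a closed invariant subspace of $\mathcal V$, and put $F(g)=(E\Psi_g)(1)$. Evaluation at $1$ is continuous on $\mathcal L^\infty$. So $F$ is a $K$-equivariant solution of $\mathcal D_\ell F=0$ of moderate growth. Moreover $F(jg)=(E\Psi_g)(j)$, and in particular $F$ transforms by $\psi_w$ under $N(\R)$.

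By Theorem~\ref{thm:pollack}, $F$ is a multiple of $\W_w$. Thus $E$ acts on all the $\Psi_g$ by one scalar, and $\mathcal V$ is irreducible.

\noindent\textbf{Step 3.}
Sending $\varphi\otimes\xi$ to the function $ug_1\mapsto\ev(\omega(ug_1)\varphi)\xi(g_1)$, where $u\in U(\R)$ and $g_1\in Mp(\R)$, identifies $\mathcal L$ with the tensor product of $\omega$ and the part of $L^2(\bn(\R)\backslash Mp(\R),\psi)$ of the same parity as $\omega$. By the Stone--von Neumann theorem, $\mathcal V$ is the tensor product of $\omega$ and an irreducible subrepresentation of the second factor. The Lie algebra $\lie{sl}_2$ acts on $\omega$ through $U(\lie u)$. It follows that
\[
\mathcal V^\infty=\Sch(X(\R))\hat\otimes D_{\kappa'}
\]
for some $\kappa'>1$, and that evaluation at $1$ is $\ev\otimes\Lambda_{1,\infty}$.

For $\Psi\in\mathcal V^\infty$, the limit of $y^{-\kappa'/2}\|\Psi(\,\cdot\,\ba(y))\|_{L^2(X(\R))}$ as $y\to0$ exists. It is a non-zero continuous seminorm, by \eqref{eq:leading}. Its finiteness and \eqref{eq:lower} give $\kappa'\le\kappa$. If $\kappa'<\kappa$, it vanishes on the components of all the $\Psi_g$, by \eqref{eq:upper}. Their span is an invariant space of smooth vectors which is dense in $\mathcal V$, hence dense in $\mathcal V^\infty$. This is a contradiction, so $\kappa'=\kappa$.

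\noindent\textbf{Step 4.}
Put $B_\infty(g)=\Psi_g$. The formula holds for $t=1$. Since $\ba(t)w_t=w_1$, we have $\W_{w_t}(g)=t^{-(\ell+1)/2}\W_{w_1}(\ba(t)g)$. On the other hand,
\[
(\ev\otimes\Lambda_{1,\infty})\circ\ba(t)=t^{n/4+\kappa/2}\,\ev\otimes\Lambda_{t,\infty}.
\]
The powers of $t$ cancel, and the formula holds for all $t>0$.
\end{proof}

\section{$p$-adic Whittaker functions}\label{s:padic}

In this section, groups are identified with their groups of $\Q_p$-points. The lattice $J(\Z_p)$ and the $E_{ij}$ define lattices in the unipotent groups above, to which we give volume one. We call $p$ \emph{good} if it has the following properties.
\begin{enumerate}
\item $p>3$ and $D$ is unramified at $p$.
\item These lattices come from a reductive model of $G$ over $\Z_p$.
\item Two points of $W(\Z_p)$ with the same unit value of $q$ are conjugate under $M(\Z_p)$.
\end{enumerate}
Almost all primes are good. For (3), this follows from the connectedness of the stabilizers, Lang's theorem and Hensel's lemma. If $e=8$, then (2) holds at every prime, since the lattices are spanned by vectors of a Chevalley basis.

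\subsection{Jacquet integrals}

Let $\mu_p$ be a character of $\Q_p^\times$ with $|\mu_p|=|\cdot|^{s_p}$ and $s_p\ge-1$. Let $I_p$ be the space of smooth functions $\phi$ on $G$, and $i_p$ the space of smooth functions $\xi$ on $Mp$, such that
\begin{align*}
\phi(umg)&=\mu_p(\nu(m))|\nu(m)|^\rho\phi(g)\qquad(u\in N,\ m\in M),\\
\xi(\bar\bn(b)\bm(r)g_1)&=\mu_p(r)^{-1}\chi(\bm(r))^{-1}|r|^{-1}\xi(g_1).
\end{align*}
When spherical vectors exist, we denote those with value one at the identity by $\phi_p^0$ and $\xi_p^0$. For $t\ne0$, the stable integral
\[
\Lambda_{t,p}(\xi)=\int\xi(\bn(b))\psi(-tb)\,db
\]
spans the space of Whittaker functionals on $i_p$ for this character.

Let $s_0\in SL_3(\Z)$ represent the transposition $(13)$. Then
\begin{equation}\label{eq:major}
|\phi(s_0u)|\le C\|\Ad(u^{-1})E_{31}\|^{-\rho-s_p}\qquad(u\in N),
\end{equation}
and $\rho+s_p\ge3$. So $\bar\phi(y)=\int\phi(s_0\exp(y+zE_{13}))\,dz$ converges for $y\in\lie g_1$. For $q(w)\ne0$, put
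\begin{equation}\label{eq:jacquet}
\W_{w,p}(\phi)=\lim_{l\to\infty}\int_{p^{-l}\lie g_1(\Z_p)}\bar\phi(y)\psi(-w(y))\,dy.
\end{equation}

\begin{lemma}\label{lem:jacquet}
\begin{enumerate}
\item The limit exists and is a non-zero $(N,\psi_w)$-equivariant functional. For $m\in M$,
\[
\W_{mw,p}(R(m)\phi)=\mu_p(\nu(m))^{-1}|\nu(m)|^\rho\,\W_{w,p}(\phi).
\]
\item For fixed $\phi$, the function $\W_{w,p}(\phi)$ of $w$ is supported in a lattice and bounded by $C|q(w)|^{-C}$.
\item If $p$ is good and $\mu_p$ is unitary and unramified, then $\W_{w,p}(\phi_p^0)$ is supported in $W(\Z_p)$ and bounded by $(p/|q(w)|)^C$, with $C$ independent of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a principal congruence subgroup $M'\subset M$ of level $p^{l_0}$ which fixes $\phi$, preserves the lattices, and on which $\mu_p\circ\nu$ is trivial. Each truncated integral in \eqref{eq:jacquet} is an $M'$-invariant function of $w$. The orbit $M'w$ is open, so it contains $w+p^lW(\Z_p)$ for some $l$. Averaging over this set shows that the sequence is constant from the index $l$ on.

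The same $l$ works when $\mu_p$ is twisted by $|\cdot|^s$ and $\phi$ varies in a flat section. So the limit is holomorphic near $\mathrm{Re}\,s\ge0$. For large $\mathrm{Re}\,s$ it is the absolutely convergent integral $\int_N\phi(s_0u)\psi_w(u)^{-1}du$. The transformation laws follow from this integral by analytic continuation. Functions supported in $Ps_0N$ show that the functional is non-zero.

The assertions on supports follow from $N$-equivariance. The maximal minors of the map $\lie m\to W$ given by the action on $w$ have no common zero outside $q=0$. So they generate, over $\Z$, a fixed non-zero multiple of a power of $q$. By Hensel's lemma, we may therefore take $l\le C(l_0+\mathrm{ord}_p\,q(w))$ for $w\in W(\Z_p)$. Other lattices are handled by scaling. By \eqref{eq:major}, the truncated integral is $O(p^{Cl})$. In case (3), we can take $l_0=1$ and all constants are uniform.
\end{proof}

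\subsection{Restriction to the Jacobi group}

Fix $T$ with $\det T\ne0$. Let $\mathcal I$ be the smooth induced representation of $G^J$ consisting of the functions with
\[
\Phi(ux\bar\bn(b)\bm(r)j)=\psi_T(u)\mu_p(r)^{-1}|r|^{-\rho}\Phi(j)
\qquad(u\in U_2,\ x\in X).
\]
By \eqref{eq:weil}, the formula
\begin{equation}\label{eq:tensor}
\Phi(ug_1)=\xi(g_1)\int_X\omega(ug_1)\varphi(x)\,dx\qquad(u\in U,\ g_1\in Mp)
\end{equation}
defines a map $\Sch(X)\otimes i_p\to\mathcal I$. It is an isomorphism. Indeed, the smooth induction of $\psi_T$ from $XU_2$ to $U$ is $\omega$, and induction from a Borel subgroup of $Mp$ commutes with tensoring by $\omega$.

\begin{proposition}\label{prop:padic}
There is a $G^J$-map $B_p:I_p\to\Sch(X)\otimes i_p$ such that
\[
\W_{w_t,p}=(\ev\otimes\Lambda_{t,p})\circ B_p\qquad\text{for all }t\ne0.
\]
\end{proposition}

\begin{proof}
Put
\[
\Phi_\phi(j)=\int_{U_2}\phi(s_0uj)\psi_T(u)^{-1}du .
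\]
We integrate first over $\exp(zE_{13}+z'E_{23})$. This converges, because \eqref{eq:major} bounds the integrand by a multiple of $\max(1,|z|^2,|z'|,|zz'|)^{-3}$. The remaining integral over $\delta_3\otimes J$ stabilizes as in Lemma~\ref{lem:jacquet}, since the orbit of $T$ under $M\cap L$ is open. Again the result is holomorphic under twisting by $|\cdot|^s$. So we may assume that all integrals converge absolutely.

The element $s_0$ conjugates $X$ and $\bar\bn(b)$ into unipotent subgroups of $P$. The group $XH_1$ preserves $\psi_T$ and the measure on $U_2$. Hence $\Phi_\phi\in\mathcal I$. Since $N=U_2Y\bn(\Q_p)$, the functional $\W_{w_t,p}(\phi)$ is a constant multiple of
\[
\int_{\Q_p}\int_Y\Phi_\phi(y\bn(b))\psi(-tb)\,dy\,db .
\]
For the function \eqref{eq:tensor}, Fourier inversion turns this into a constant multiple of $\varphi(0)\Lambda_{t,p}(\xi)$. Both constants are positive and independent of $t$. We define $B_p\phi$ to be their product times $\Phi_\phi$.
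\end{proof}

\subsection{The unramified case}

\begin{lemma}\label{lem:unram}
Let $\mu_p=|\cdot|^{\lambda-\rho}$ with $\mathrm{Re}\,\lambda=\rho$. Suppose either that $p$ is good, $T\in J(\Z_p)$ and $\det T$ is a unit, or that $e=8$ and $T=1$.
\begin{enumerate}
\item $\Delta_p:=\Phi_{\phi_p^0}(1)$ is independent of $T$, and $|\Delta_p|\ge1/8$.
\item The $G^J(\Z_p)$-fixed vectors in $\mathcal I$ form a line.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\phi_p^0(g)=\|\Ad(g^{-1})E_{13}\|^{-\lambda}$, and we may compute for large $\mathrm{Re}\,\lambda$. The brackets in \S\ref{ss:structure} give
\[
\Ad(\exp(\delta_3\otimes b))E_{31}=E_{31}+\delta_1\otimes b+v_2\otimes b^\#+\det(b)E_{23}.
\]
After we apply $1+zE_{13}+z'E_{23}\in SL_3$, the norm of this vector becomes
\[
\max\bigl(1,|z|^2,|z'|,|\det b-zz'|,\|b\|,\|zb\|,\|b^\#\|\bigr).
\]
For $b_0\in J(\Z_p)$, this expression is unchanged by the substitution
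\[
b\mapsto b+zb_0,\qquad z'\mapsto z'+(b^\#,b_0)+z(b,b_0^\#)+z^2\det b_0 .
\]
The character is multiplied by $\psi(z(T,b_0))$, so the region $|z|>1$ contributes nothing.

For $|z|\le1$ the norm is $\max(|z'|,\mathrm n(b))$, where $\mathrm n(b)=\max(1,\|b\|,\|b^\#\|,|\det b|)$. Integration over $z'$ gives
\[
\Delta_p=\frac{1-p^{-\lambda}}{1-p^{1-\lambda}}\,S_p(\lambda-1),\qquad
S_p(s)=\int_J\mathrm n(b)^{-s}\psi((T,b))\,db .
\]
Here $S_p$ is the Siegel series of a unimodular $T$. By \cite{Sh}, \cite{Y} and \cite{Ka},
\[
\frac{S_p(s)}{1-p^{-s}}=
\begin{cases}
1-p^{2-2s}&(e=1),\\
(1-\chi_D(p)p^{1-s})(1-p^{2-s})&(e=2),\\
(1-p^{e/2-s})(1-p^{e-s})&(e=4,8),
\end{cases}
\]
where $\chi_D$ is the quadratic character of the field $D$. For $\mathrm{Re}\,\lambda=\rho$, the number $\Delta_p$ is thus a product of at most three factors, each of modulus at least $1/2$.

(2) By the Iwasawa decomposition, a fixed vector $\Phi$ is determined by the function $\Phi(\exp(v_1\otimes y))$, which has period $J(\Z_p)$. Invariance under $\exp(\Z_pE_{21})$ forces $(T,y^\#)\in\Z_p$ on its support. The lattice $J(\Z_p)$ is maximal for this quadratic form. Indeed, it is unimodular in the first case, and in the second case
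\begin{equation}\label{eq:lattice}
\tr y^\#=(y_1+y_3)(y_2+y_3)-y_3^2-\sum x_j\bar x_j,
\end{equation}
where $y_j$ and $x_j$ are the entries of $y$. So the support lies in $J(\Z_p)$. A non-zero fixed vector exists by (1).
\end{proof}

In the first case of the lemma, the constants in Proposition~\ref{prop:padic} are equal to one. Thus
\begin{equation}\label{eq:spherical}
B_p\phi_p^0=\Delta_p\,\mathbf 1_{X(\Z_p)}\otimes\xi_p^0 .
\end{equation}

\section{Construction of the lifts}\label{s:lift}

Let $\kappa\ge2$ and $\ell=\kappa+n/2-1\in\Z$. Let $\sigma$ be an irreducible cuspidal representation of $Mp(\A)$ with $\sigma_\infty=D_\kappa$ and with no supercuspidal component. For $F_4$, it is a representation of $SL_2(\A)$.

Each $\sigma_p$ is a quotient of $i_p$ for some $\mu_p$, and $|s_p|\le1$ by unitarity. For almost all $p$, the character $\mu_p$ is unramified, and it is unitary by Deligne's theorem and the Shimura correspondence. Let $S$ be a finite set of primes outside which this holds and $p$ is good. Put $\mu=\prod\mu_p$ and $I(\mu)=\bigotimes'I_p$. Fix a surjection $\Theta:D_\kappa\otimes\bigotimes'i_p\to\sigma$.

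\subsection{The coefficients}

Suppose $p\notin S$ and $t\in\Z_p^\times$. In the integral $\Lambda_{t,p}(\xi_p^0)$, the shell $|b|=p$ gives a Gauss sum and the larger shells give zero. Hence
\[
|\Lambda_{t,p}(\xi_p^0)-1|\le p^{-1/2}.
\]
We denote this value by $\varepsilon_p(t)$, and extend it to a function on $\Q_p^\times/\Q_p^{\times2}$ by $\varepsilon_p(t)=1$ if $\mathrm{ord}_p\,t$ is odd. For $p\in S$, put $\varepsilon_p=1$, and replace $\Delta_p$ by $1$ in what follows. For rational $t>0$ and $w\in\Omega(\Q)=\Omega\cap W(\Q)$, define
\[
\Lambda_{t,\fin}=\bigotimes_p\frac{\Lambda_{t,p}}{\varepsilon_p(t)},\qquad
\W_{w,\fin}=\bigotimes_p\frac{\W_{w,p}}{\Delta_p\,\varepsilon_p(-q(w))}.
\]
These products make sense. Indeed, suppose $p\notin S$, $w\in W(\Z_p)$ and $q(w)$ is a unit. Then $w$ is conjugate to $(0,1,0,q(w)/4)$ under $M(\Z_p)$, so the $p$-th factor takes the value $1$ on $\phi_p^0$ by \eqref{eq:spherical}.

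By uniqueness of Whittaker functionals, there are numbers $\beta(t)$, not all zero, such that
\begin{equation}\label{eq:beta}
\int_{\Q\backslash\A}\Theta(\xi_\infty\otimes\xi)(\bn(b))\psi(-tb)\,db
=\beta(t)\Lambda_{t,\infty}(\xi_\infty)\Lambda_{t,\fin}(\xi)\qquad(t>0).
\end{equation}
The left side is zero for $t\le0$. Note that $\beta(t)\Lambda_{t,\fin}(\xi)$ is the $t$-th Fourier coefficient of the holomorphic cusp form $\Theta(\xi_\kappa\otimes\xi)$. For $\phi\in I(\mu)$, put
\begin{equation}\label{eq:Fw}
F_w(g)=\beta(-q(w))\,\W_{w,\fin}(R(g_\fin)\phi)\,\W_w(g_\infty).
\end{equation}

\begin{lemma}\label{lem:coeff}
\begin{enumerate}
\item $F_{mw}(mg)=F_w(g)$ for $m\in M(\Q)$.
\item For fixed $\phi$, the function $\beta(-q(w))\W_{w,\fin}(\phi)$ is supported in a lattice and bounded by $C\|w\|^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:homog} and Lemma~\ref{lem:jacquet} (1), and since $\ell+1-\rho=\kappa-1$, the assertion follows from
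\begin{equation}\label{eq:scale}
\beta(r^2t)=\mathrm{sgn}(r)^\ell|r|^{\kappa-1}\mu(r)^{-1}\beta(t)\qquad(r\in\Q^\times).
\end{equation}
To prove this, we use the local identities
\begin{align*}
\chi_p(\bm(r))\,\Lambda_{t,p}\circ\bm(r)&=\mu_p(r)^{-1}|r|_p\,\Lambda_{r^2t,p},\\
\chi_\infty(\bm(r))\,\Lambda_{t,\infty}\circ\bm(r)&=\mathrm{sgn}(r)^\ell|r|^\kappa\,\Lambda_{r^2t,\infty}.
\end{align*}
For the sign, note that $R_1$ has signature $(n-1,1)$. So the tensor product of its Gaussian with $\xi_\kappa$ has weight $(n-2)/2+\kappa=\ell$. Now \eqref{eq:scale} follows from \eqref{eq:beta}, the invariance of cusp forms under $\bm(r)$, and the product formula for $\chi$.

(2) The support condition and the bound for $\W_{w,\fin}(\phi)$ follow from Lemma~\ref{lem:jacquet} (2), (3), the lower bounds for $\Delta_p$ and $\varepsilon_p$, and the fact that the factors with $p\nmid q(w)$ are $1$ outside a fixed finite set.

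By \eqref{eq:scale}, it remains to bound $\beta(t)$ for square-free integers $t$. If $p\in S$ or $p\mid t$, let $\xi_p$ be the function supported in the open cell with $\xi_p(\bn(b))=\mathbf 1_{\Z_p}(b)$. Otherwise let $\xi_p=\xi_p^0$. Then $\Lambda_{t,\fin}(\xi)=1$. For $p\notin S$, the representation $i_p$ is unitary, and $\xi_p$ is an Iwahori-fixed vector of norm at most one. So $\Theta(\xi_\kappa\otimes\xi)$ is a holomorphic cusp form of level at most $Ct$, with bounded $L^2$-norm. By the mean value inequality, it is at most $Ct^C$ on the horocycle $y=1/t$. Hence $|\beta(t)|\le Ct^C$.
\end{proof}

\subsection{The Fourier series}

Write $a(w)$ for the first coordinate of $w$. Let $B_1=H_1\cap P$, a Borel subgroup of $H_1$. With $w$ running over $\Omega(\Q)$, define
\begin{equation}\label{eq:F}
F^0=\sum_{a(w)=0}F_w,\qquad F^1=\sum_{a(w)\ne0}F_w,\qquad
F(g)=F^0(g)+\sum_{\gamma\in B_1(\Q)\backslash H_1(\Q)}F^1(\gamma g).
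\end{equation}
The group $(M\cap Q)(\Q)$ preserves the condition $a(w)=0$. So $F^0$ and $F^1$ are invariant under $(P\cap Q)(\Q)$, and the last sum is meaningful.

\begin{lemma}\label{lem:conv}
The series \eqref{eq:F}, summed over $w$ and $\gamma$, and all its right derivatives converge absolutely and locally uniformly. For fixed $g_\fin$, they are bounded by powers of $\|g_\infty\|$.
\end{lemma}

\begin{proof}
For $F^0$, this follows from Lemmas~\ref{lem:bound} and \ref{lem:coeff}. For the rest, choose $\gamma\in H_1(\Z)$. Then $R(\gamma g_\fin)\phi$ runs over a finite set, so one lattice and one bound serve in Lemma~\ref{lem:coeff} (2).

Let $r\ge1$ be the length of the bottom row of $\gamma\in SL_2(\Z)$. Then $\gamma\in N(\R)mK$ with $m=\diag(r^{-1},r,1)$, and
\[
m^{-1}(a,T,c,d)=(ra,T,r^{-1}c,r^{-2}d).
\]
If $w$ is in the lattice and $a\ne0$, then
\[
\|m^{-1}w\|\ge C^{-1}\max(r,r^{-2}\|w\|)\ge C^{-1}(r+\|w\|^{1/3}).
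\]
Since $|\nu(m)|\le1$, Lemma~\ref{lem:bound} with large $A$ gives the assertion.
\end{proof}

\subsection{Automorphy}\label{ss:auto}

\begin{proposition}\label{prop:Q}
$F^0$ is left invariant under $Q(\Q)$.
\end{proposition}

\begin{proof}
Since $Q(\Q)=(P\cap Q)(\Q)H_1(\Q)$, it is enough to consider $H_1(\Q)$. By Lemma~\ref{lem:Omega} (1), \S\ref{ss:jacobi} and Lemma~\ref{lem:coeff} (1), $F^0$ is the sum over \emph{definite} $T\in J(\Q)$ of
\[
F_T(g)=\sum_{x\in X(\Q)}\sum_{t>0}F_{w_t}(xg).
\]
Fix $T$ and $g$. By \eqref{eq:spherical}, the map $B_\fin=\bigotimes\Delta_p^{-1}B_p$ is defined on $I(\mu)$. Put
\[
B=B_\infty(g_\infty)\otimes B_\fin(R(g_\fin)\phi).
\]
Theorem~\ref{thm:real} and Proposition~\ref{prop:padic} give
\[
F_{w_t}(jg)=\bigl(\ev\otimes\beta(t)\Lambda_{t,\infty}\Lambda_{t,\fin}\bigr)(j\cdot B)
\qquad(j\in G^J(\A)).
\]
By \eqref{eq:beta}, the sum over $t$ of the second functionals is $\Theta_1:\xi\mapsto\Theta(\xi)(1)$. The sum of the $X(\Q)$-translates of $\ev$ is $\theta$. Both series converge absolutely on Fr\'echet spaces, so they are dominated by continuous seminorms and may be summed on the completed tensor product. We obtain
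\[
F_T(jg)=(\theta\otimes\Theta_1)(j\cdot B).
\]
The functional $\theta\otimes\Theta_1$ is $G^J(\Q)$-invariant. Hence $F_T(\gamma g)=F_T(g)$ for $\gamma\in H_1(\Q)$.
\end{proof}

\begin{theorem}\label{thm:main}
The map $\phi\mapsto F$ is a non-zero $G(\A_\fin)$-map from $I(\mu)$ to $S_\ell(G)$. The constant term of $F$ along $N_0$ is $\sum_{w\in\Omega(\Q)}F_w$.
\end{theorem}

\begin{proof}
\textbf{Step 1.}
Both $B_1(\Q)\backslash H_1(\Q)$ and $(P\cap Q)(\Q)\backslash Q(\Q)$ parametrize the lines in $\Q E_{13}\oplus\Q E_{23}$. Together with Proposition~\ref{prop:Q}, this shows that $F$ is $Q(\Q)$-invariant.

\noindent\textbf{Step 2.}
Let $s_2$ be the Weyl element of $H_2$, and put $u_2(b)=\exp(b\,v_2\otimes e_{11})$. The group $H_2$ acts on the pair $(a,(T,e_{11}))$ by its standard representation. By Lemma~\ref{lem:Omega} (1),
\begin{equation}\label{eq:nonzero}
(a,(T,e_{11}))\ne(0,0)\qquad\text{on }\Omega .
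\end{equation}
So $(b,w)\mapsto(s_2u_2(b))^{-1}w$ is a bijection from $\Q\times\{w\in\Omega(\Q)\mid a(w)=0\}$ onto $\{w\in\Omega(\Q)\mid a(w)\ne0\}$. By Lemma~\ref{lem:coeff} (1),
\[
F^1(g)=\sum_{b\in\Q}F^0(s_2u_2(b)g).
\]
Now $(H\cap Q)\backslash H$ is a projective plane. Its rational points are represented exactly once by $1$ and the elements $s_2u_2(b)\gamma$, with $b\in\Q$ and $\gamma\in B_1(\Q)\backslash H_1(\Q)$. Lemma~\ref{lem:conv} allows us to rearrange \eqref{eq:F} as
\[
F(g)=\sum_{\gamma\in(H\cap Q)(\Q)\backslash H(\Q)}F^0(\gamma g).
\]
Thus $F$ is $H(\Q)$-invariant. By the Bruhat decomposition, $Q(\Q)$ is a maximal subgroup of $G(\Q)$, and it does not contain $s_2$. Therefore $F$ is $G(\Q)$-invariant.

\noindent\textbf{Step 3.}
Every term of \eqref{eq:F} is killed by $\mathcal D_\ell$, and all terms have the same infinitesimal character. By Lemma~\ref{lem:conv}, $F$ is an automorphic form with $\mathcal D_\ell F=0$.

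If $\gamma\notin B_1$, then $\Ad(\gamma)E_{13}$ has a non-zero $E_{23}$-component. So, for $a(w)\ne0$, the term $F_w(\gamma g)$ transforms by a non-trivial character of $N_0(\A)$. This gives the constant term along $N_0$. In particular, $F_w$ is the $\psi_w$-th Fourier coefficient of $F$. It is non-zero for some $w$ and $\phi$, because $\beta\ne0$ and $\W_{w,\fin}\ne0$.

Finally, \eqref{eq:nonzero} shows that the constant term of $F$ vanishes along the abelian group generated by the vectors \eqref{eq:top}. This group lies in the unipotent radical of every proper standard parabolic subgroup. Hence $F$ is cuspidal.
\end{proof}

\subsection{Forms of level one}

Let $f\in S_{2k}(SL_2(\Z))$ be an eigenform with eigenvalues $p^{k-1/2}(\alpha_p+\alpha_p^{-1})$, and let $h$ be the corresponding form in Kohnen's plus space. The form $h$ generates an irreducible representation of $Mp(\A)$. At every prime, including $2$, the component is an irreducible principal series. The inducing character is the unramified character with $\mu_p(p)=\alpha_p$, multiplied by the torus character of the Weil representation of $(-1)^kx^2$ (cf. \cite{HI}).

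By \eqref{eq:R1}, $\chi^{-1}$ is the torus character of $-x^2$ when $e=4,8$. When $e=2$ it is that of $d_Dx^2$, where $-d_D$ is the discriminant of $D$. When $e=1$ it is trivial. Theorem~\ref{thm:main} therefore gives the following.

\begin{corollary}
In each of the following cases, $f$ has a non-zero lift to $S_\ell(G)$.
\[
\begin{array}{c|c|c|c|c}
G&k&\sigma\text{ generated by}&\mu_p(p)&\ell\\ \hline
F_4&\text{arbitrary}&f(\tau)&\alpha_p^2&2k+2\\
E_6&\text{even}&h(d_D\tau)&\alpha_p&k+4\\
E_7&\text{odd}&h(\tau)&\alpha_p&k+7\\
E_8&\text{odd}&h(\tau)&\alpha_p&k+13
\end{array}
\]
\end{corollary}

\begin{theorem}\label{thm:E8}
Let $G$ be of type $E_8$ and let $k$ be odd. The lift $F$ of $\phi^0=\bigotimes\phi_p^0$ is a non-zero $G(\widehat\Z)$-invariant Hecke eigenform in $S_{k+13}(G)$. Its Satake parameter at every $p$ is that of $I_p$. After multiplication by a constant, its constant term along $N_0$ is given on $G(\R)$ by
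\[
\sum_{w\in\Omega\cap W(\Z)}c_F(w)\W_w,
\qquad\text{with}\quad c_F(w)=c_h(-q(w))\ \text{ for }w=(0,1,c,d).
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main}, only the last formula needs a proof, and it implies $F\ne0$. Take $T=1$. Then $H_1(\Z)$ is generated by $\bn(1/4)$ and $\bar\bn(4)$, and $\bn(1/4)$ acts on $\Sch(X)$ by $\psi(-\tr x^\#)$.

By \eqref{eq:lattice}, the quadratic lattice $(J(\Z),-\tr x^\#)$ is the sum of $(\Z,x^2)$ and an even unimodular lattice of signature $(25,1)$. Its dual lattice consists of the $x$ for which $c=1\times x$ is integral. The two cosets are distinguished by the class $r\in\{0,1\}$ of $\tr c$ modulo $2$. Let $\varphi_r\in\Sch(X(\A_\fin))$ be the characteristic functions of their closures. They are fixed by $U(\widehat\Z)$. Under $H_1(\widehat\Z)$, they transform by the Weil representation of the discriminant form $(\Z/2\Z,r^2/4)$.

Let $\xi_r\in\bigotimes'i_p$ correspond to the cusp form
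\[
\sum_{t\equiv-r\bmod4}c_h(t)e^{2\pi it\tau},
\]
which is a combination of translates of $h$. By the correspondence between the plus space and Jacobi forms of index one \cite[\S5]{EZ}, the pair $(\xi_0,\xi_1)$ transforms by the dual of that Weil representation. So $\varphi_0\otimes\xi_0+\varphi_1\otimes\xi_1$ is fixed by $G^J(\widehat\Z)$. By Lemma~\ref{lem:unram}, which now holds at every prime, $B_\fin\phi^0$ is a non-zero multiple of this vector.

Let $w=(0,1,c,d)=x^{-1}w_t$ be integral. Then $t\equiv-r\bmod4$ by \eqref{eq:R1}. Up to a fixed non-zero constant, Proposition~\ref{prop:padic} gives
\[
c_F(w)=\beta(t)\W_{w_t,\fin}(R(x)\phi^0)=\beta(t)\Lambda_{t,\fin}(\xi_r)=c_h(t).\qedhere
\]
\end{proof}

The Satake parameter of $F$ lies in the subgroup $SL_2\cdot E_7$ of $E_8(\C)$. Its first component is $\diag(\alpha_p,\alpha_p^{-1})$, and its second is the parameter of the trivial representation of $E_7$. If $\pi$ is the unitary cuspidal representation attached to $f$, then the $L$-function of $F$ of degree $248$ is
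\[
L(s,\pi,\Ad)
\prod_{m\in\{10,18,28\}}\prod_{j=1}^{m}L\Bigl(s+\frac{m+1}2-j,\pi\Bigr)
\prod_{m\in\{1,5,7,9,11,13,17\}}\prod_{j=-m}^{m}\zeta(s+j).
\]

\end{document}
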